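\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title[Almost split sequences over tame algebras]{Almost split sequences over tame algebras\\ have at most five middle terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\add}{\operatorname{add}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\lto}{\longrightarrow}
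\newcommand{\xto}{\xrightarrow}
\def\G{\mathcal G}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\bbN{\mathbb N}
\def\bbZ{\mathbb Z}
\def\fm{\mathfrak m}
\def\t{\tau}
\def\De{\Delta}
\def\Ga{\Gamma}
\def\La{\Lambda}

\begin{document}

\begin{abstract}
Brenner's conjecture on almost split sequences is proved: over a tame algebra the middle term has at most five indecomposable summands, and five occur only if one of them is projective and injective. This holds for all generically tame artin algebras. It is also shown that a regular Auslander-Reiten component of such an algebra is a tube or of the form $\bbZ\De$ for an infinite Dynkin diagram. Both results come from a lifting theorem for modules over a hereditary algebra which is attached to finitely many $\t$-orbits. Its proof applies Auslander-Reiten duality to modules of infinite length.
\end{abstract}

\maketitle

\section{Introduction}

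For an artin algebra $\La$, Auslander-Reiten duality can be expressed by the formula
\begin{equation}\label{eq:defect}
D\xi^*(C)\cong\xi_*(\t C),\qquad \t C=D\Tr C,
\end{equation}
which compares the two defects of a short exact sequence $\xi$. The module $C$ is finitely presented, but the terms of $\xi$ are arbitrary. The formula is due to Auslander \cite{Au1978}, and Krause \cite{Kr2016} has extended it to locally finitely presented Grothendieck categories. The best known consequence of the duality is the existence of almost split sequences \cite{AR1975}
\begin{equation}\label{eq:ass}
0\lto X\lto Y_1\oplus\dots\oplus Y_r\lto Z\lto 0\qquad(Y_i\text{ indecomposable}).
\end{equation}

A basic problem is to understand what these sequences reveal about the representation type of $\La$. Bautista and Brenner \cite{BB1981} proved that $r\le4$ when $\La$ is of finite type, and that $r=4$ forces one of the $Y_i$ to be projective and injective. For simpler proofs and generalisations see Liu \cite{Li1993a} and Krause \cite{Kr1994}. Brenner conjectured that $r\le 5$ for a tame algebra over an algebraically closed field. De la Pe\~na and Takane \cite{PT1999} proved this when all $Y_i$ are directing. Malicki, de la Pe\~na and Skowro\'nski \cite{MPS2014} proved it for cycle-finite algebras, and they recorded the expectation that it holds for every generically tame artin algebra.

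We settle the conjecture in this general form. The \emph{endolength} of a module is its length over its endomorphism ring, and a module is \emph{generic} if it is indecomposable, of infinite length, and of finite endolength. The algebra $\La$ is \emph{generically tame} if for each $d$ there are only finitely many generic modules of endolength $d$, up to isomorphism. A finite dimensional algebra over an algebraically closed field is generically tame if and only if it is tame or of finite type, by a theorem of Crawley-Boevey \cite{CB1991}.

\begin{thm}\label{th:five}
Let $\La$ be a generically tame artin algebra. In an almost split sequence \eqref{eq:ass} we have $r\le5$. If $r=5$, then exactly one of the $Y_i$ is projective and injective.
\end{thm}

Theorem~\ref{th:weight} gives a sharper bound which takes the valuation of the Auslander-Reiten quiver into account. It shows for instance that $\dim\rad(X,Y)/\rad^2(X,Y)\le2$ for all indecomposable modules $X,Y$ over a tame algebra.

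The method also restricts the global shape of the Auslander-Reiten quiver. A component is \emph{regular} if it contains neither projective nor injective modules. Over a tame algebra, almost all indecomposable modules of each dimension lie in homogeneous tubes \cite{CB1988}, but this gives no information about the remaining components. The next result is a counterpart for tame algebras of Webb's theorem on group algebras \cite{We1982}.

\begin{thm}\label{th:regular}
A regular Auslander-Reiten component of a generically tame artin algebra is a stable tube or of the form $\bbZ\De$, with $\De$ of type $A_\infty$, $B_\infty$, $C_\infty$, $D_\infty$, or $A_\infty^\infty$.
\end{thm}

The types $B_\infty$ and $C_\infty$ do not arise over an algebraically closed field. We do not decide whether $A_\infty$ occurs. Non-regular components are covered by Theorem~\ref{th:shape}.

Both theorems are proved by showing that a wild piece of the Auslander-Reiten quiver produces many generic modules. The relevant pieces are full subquivers of the form $\bbN\De$ with $\De$ finite; we call them \emph{strips} (Definition~\ref{de:strip}). A strip may be a small part of its component.

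\begin{thm}\label{th:intro-lift}
Let $\La$ be an artin algebra and consider a strip whose base $\De$ is not of Dynkin type. There are a hereditary artin algebra $H$ of type $\De$, a finitely generated $H$-module $R$ without preprojective summands, and a functor
\[\Phi\colon\Mod\La\lto\Mod H\]
that preserves direct sums and finite length, such that every $H$-module $V$ with $\Hom_H(R,V)=0$ is isomorphic to $\Phi(N)$ for some $\La$-module $N$.
\end{thm}

The precise version is Theorem~\ref{th:lift}. To explain the idea, let $T$ be the direct sum of the modules in $\De$. If $\De$ is a section of a whole component and $\Hom_\La(T,\t T)=0$, then a factor algebra of $\La$ is tilted of type $\De$, by the criterion of Liu and Skowro\'nski \cite{Li1993c,Sk1993}. In general there is no control over the morphisms in the infinite radical, and this criterion does not apply. We work instead modulo the neighbours of the strip. There may be infinitely many of them, but the set of neighbours is closed under $\t$ up to finitely many exceptions. Formula \eqref{eq:defect} turns this into an exactness property, and the exceptions are collected in the module $R$. For $\De$ wild, the condition $\Hom_H(R,V)=0$ still leaves enough modules.

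The lifting theorem is established in Section~\ref{se:strips}, and Section~\ref{se:generic} uses it to construct generic modules. In Section~\ref{se:tame} we find the strips that are needed for Theorems~\ref{th:five} and~\ref{th:regular}.

\section{Auslander-Reiten duality for strips}\label{se:strips}

Throughout, $\La$ is an artin algebra over a commutative artinian ring $k$. Passing to a block, we assume that $k$ is local, with maximal ideal $\fm$ and residue field $\kappa$. Modules are right modules, $D$ is the Matlis duality over $k$, and $\ell(X)$ is the length of $X$ over $k$.

\subsection*{The Auslander-Reiten quiver}

We collect some standard facts from \cite[Chapters~V and~VII]{ARS1995}. The vertices of the Auslander-Reiten quiver $\Ga_\La$ are identified with indecomposable modules of finite length. For vertices $X,Y$ set
\[F_X=\End_\La(X)/\rad\End_\La(X)\qquad\text{and}\qquad\Irr(X,Y)=\rad(X,Y)/\rad^2(X,Y).\]
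There is an arrow $X\to Y$ if $\Irr(X,Y)\ne0$. Its \emph{valuation} $(a,b)$ consists of the dimensions of $\Irr(X,Y)$ over $F_Y$ and over $F_X$. Thus $a\,\ell(F_Y)=b\,\ell(F_X)$.

Minimal left and minimal right almost split morphisms are called \emph{source maps} and \emph{sink maps}. A radical morphism $X\to E$ is a source map if and only if for each vertex $Y$ its components $X\to Y$ yield an $F_Y$-basis of $\Irr(X,Y)$. A sink map $E'\to Y$ induces an isomorphism
\begin{equation}\label{eq:irr}
\Hom_\La(X,E')/\rad(X,E')\xto{\ \sim\ }\Irr(X,Y).
\end{equation}
In particular, $Y$ occurs $a$ times in $E$, and $X$ occurs $b$ times in $E'$.

If $X$ is not injective, then $F_X\cong F_{\t^{-1}X}$, and the arrows $X\to Y$ with valuation $(a,b)$ correspond to the arrows $Y\to\t^{-1}X$ with valuation $(b,a)$. We set $\t X=0$ for $X$ projective and $\t^{-1}X=0$ for $X$ injective. Every source map $X\to E$ then satisfies
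\begin{equation}\label{eq:length}
\ell(E)\le\ell(X)+\ell(\t^{-1}X),
\end{equation}
with strict inequality precisely when $X$ is injective.

\subsection*{The defect and quotients of Hom functors}

Let $\xi\colon0\to X\to Y\to Z\to0$ be an exact sequence in $\Mod\La$. Its defects $\xi_*$ and $\xi^*$ are the cokernels of
\[\Hom_\La(Y,-)\lto\Hom_\La(X,-)\qquad\text{and}\qquad\Hom_\La(-,Y)\lto\Hom_\La(-,Z).\]
We use \eqref{eq:defect} in the following form; see \cite[Theorem~III.4.1]{Au1978} or \cite[Section~3]{Kr2016}. For a finitely generated module $C$,
\begin{equation}\label{eq:vanish}
\xi_*(\t C)=0\quad\iff\quad\xi^*(C)=0.
\end{equation}

Fix a finitely generated module $T$ and a set $\G$ of finitely generated modules. For any module $X$ put
\[\Psi_\G(X)=\Hom_\La(T,X)/\{\phi\mid\phi\text{ factors through a module in }\add\G\}.\]
Then $\Psi_\G(T)$ is a factor algebra of $\End_\La(T)$, and $\Psi_\G$ is a functor into the category of modules over it. This functor vanishes on $\G$ and preserves direct sums. In particular, $\Psi_\G(X\otimes_kQ)\cong\Psi_\G(X)\otimes_kQ$ for every free $k$-module $Q$.

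\begin{lem}\label{le:exact}
Suppose that $\xi^*(G)=0$ for all $G\in\G$. Then $\xi$ induces an exact sequence
\[\Psi_\G(X)\lto\Psi_\G(Y)\lto\Psi_\G(Z)\lto\xi^*(T)\lto0.\]
\end{lem}
\begin{proof}
A composite $T\to G\to Z$ with $G\in\add\G$ lifts to a composite $T\to G\to Y$. Thus the subgroup that is factored out of $\Hom_\La(T,Y)$ maps onto the one that is factored out of $\Hom_\La(T,Z)$. The assertion now follows from the exact sequence which defines $\xi^*(T)$.
\end{proof}

\subsection*{Strips}

\begin{defn}\label{de:strip}
Let $\De$ be a finite connected full subquiver of $\Ga_\La$ without oriented cycles. The set $\cS=\{\t^{-n}X\mid X\in\De,\ n\ge0\}$ is a \emph{strip} with \emph{base} $\De$ provided that
\begin{enumerate}
\item the modules $\t^{-n}X$ are non-zero, non-projective, and pairwise non-isomorphic;
\item every arrow of $\Ga_\La$ from $\cS$ to $\De$ starts in $\De$.
\end{enumerate}
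\end{defn}

A strip contains no injective module, and $\t X\notin\cS$ for $X\in\De$. Consider an arrow $\t^{-m}X\to\t^{-n}Y$ with $X,Y\in\De$. If $m\ge n$, it yields an arrow $\t^{-(m-n)}X\to Y$, so $m=n$. If $m<n$, it yields an arrow $\t^{-(n-m-1)}Y\to X$, so $n=m+1$. Hence the full valued subquiver of $\Ga_\La$ on $\cS$ is $\bbN\De$. It has no oriented cycles, and each of its vertices has only finitely many predecessors in $\cS$.

For the rest of this section fix a strip $\cS$ with base $\De$. Let $\G_n$ be the finite set of vertices outside $\cS$ that have an arrow to $\t^{-m}\De$ for some $0\le m\le n$. Set
\[\G=\bigcup_{n\ge0}\G_n,\qquad G_n=\bigoplus_{G\in\G_n}G,\qquad T=\bigoplus_{X\in\De}X,\qquad U=\t T\oplus\t G_0\oplus D\La.\]
Every neighbour of a vertex in $\cS$ belongs to $\cS\cup\G$, because an arrow $X\to Y$ with $X\in\cS$ yields an arrow $Y\to\t^{-1}X$. The point of the following observation is that $U$ does not depend on $n$.

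\begin{lem}\label{le:closed}
The module $U$ has no direct summand in $\cS$, and for all $n\ge0$ we have
\[\t(T\oplus G_n)\in\add(G_n\oplus U).\]
\end{lem}
\begin{proof}
If $G$ is a vertex outside $\cS$, then $\t G\notin\cS$, since $\cS$ is closed under $\t^{-1}$. Together with the above remarks this gives the first assertion. Now let $G\in\G_n\setminus\G_0$ be non-projective. There is an arrow $G\to\t^{-m}X$ with $X\in\De$ and $1\le m\le n$, and therefore an arrow $\t G\to\t^{-(m-1)}X$. Thus $\t G\in\G_n$.
\end{proof}

\subsection*{The hereditary algebra of a strip}

Write $\Psi=\Psi_\G$ and $H=\Psi(T)$. The next two lemmas adapt the usual knitting procedure to an ideal quotient of the module category; for a general study of such quotients see \cite{Iy2005}. Note that Lemma~\ref{le:exact} applies to every almost split sequence ending in $\cS$, since $\cS$ and $\G$ are disjoint.

\begin{lem}\label{le:hereditary}
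The algebra $H$ is hereditary, and $\Psi$ identifies $\De$ with the full valued subquiver of $\Ga_H$ given by the projective modules. For $X\in\De$, the functor $\Psi$ induces an isomorphism $F_X\cong F_{\Psi X}$ and takes the sink map of $X$ to a sink map.
\end{lem}
\begin{proof}
The kernel of $\End_\La(T)\to H$ is contained in the radical. So the modules $\Psi X$ with $X\in\De$ represent the indecomposable projective $H$-modules without repetition, and $F_X\cong F_{\Psi X}$.

Let $\xi\colon0\to\t X\to E\to X\to0$ be almost split. Either $E$ lies in $\add\G$, or $E$ has a summand in $\cS$ and then $\t X\in\G$. In both cases $\Psi(\t X)\to\Psi E$ is zero. As $\xi^*(T)$ is the top of $\Psi X$, Lemma~\ref{le:exact} gives $\Psi E\cong\rad\Psi X$. The indecomposable summands of $E$ lie in $\De\cup\G$, so this radical is projective and $H$ is hereditary. Moreover, for $Y\in\De$ the multiplicity of $\Psi Y$ in $\rad\Psi X$ equals that of $Y$ in $E$. This multiplicity and the lengths of $F_X$ and $F_Y$ determine the valuation.
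\end{proof}

\begin{lem}\label{le:knit}
Suppose that $\De$ is not of Dynkin type.
\begin{enumerate}
\item We have $\Psi(\t^{-n}X)\cong\t_H^{-n}\Psi X$ for all $X\in\De$ and $n\ge0$.
\item If $W$ is a finitely generated $\La$-module having no summand in $\cS$, then $\Hom_H(\Psi W,P)=0$ for every preprojective $H$-module $P$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The algebra $H$ is connected and representation-infinite. Its preprojective component is therefore $\bbN\De$ and contains no injective module, and the endomorphism rings of its vertices are division rings \cite[Chapter~VIII]{ARS1995}.

Let $Z\in\cS$. We show by induction on the number of its predecessors in $\cS$ that $\Psi Z$ is the corresponding preprojective module, that $\Psi$ induces $F_Z\cong F_{\Psi Z}$, and that $\Psi$ takes the sink map of $Z$ to a sink map. For $Z\in\De$ this is Lemma~\ref{le:hereditary}. Otherwise there is an almost split sequence $\xi\colon0\to X\to E\to Z\to0$ with $X\in\cS$.

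Let $Y\in\cS$ be a summand of $E$, with sink map $E'\to Y$. The induction hypothesis applies to $X$, to $Y$, and to the summands of $E'$ in $\cS$. The other indecomposable summands of $E'$ are annihilated by $\Psi$. Hence $\Psi$ induces an isomorphism
\[\Hom_\La(X,E')/\rad(X,E')\xto{\ \sim\ }\Hom_H(\Psi X,\Psi E')/\rad(\Psi X,\Psi E'),\]
and by \eqref{eq:irr} an isomorphism $\Irr(X,Y)\cong\Irr(\Psi X,\Psi Y)$. The modules $\Psi Y$ which arise in this way are precisely the immediate successors of $\Psi X$ in $\Ga_H$. It follows that $\Psi X\to\Psi E$ is a source map. Its cokernel is $\Psi Z$ by Lemma~\ref{le:exact}, because $\xi^*(T)=0$. Thus
\[0\lto\Psi X\lto\Psi E\lto\Psi Z\lto0\]
is almost split. Finally, the homomorphism of division rings $F_Z\to F_{\Psi Z}$ is bijective, since $\ell(F_Z)=\ell(F_X)=\ell(F_{\Psi X})=\ell(F_{\Psi Z})$.

(2) A morphism from a vertex of $\cS$ to $W$ factors through the source map of this vertex, and the target of the source map lies in $\add(\cS\cup\G)$. Apply this $m$ times to the morphisms $T\to W$. We see that $\Psi W$ is generated by the modules $\Psi Y$, where $Y$ is the end of a path of length $m$ in $\cS$. For large $m$ none of these is a predecessor of a summand of $P$ in the preprojective component, by (1). So they admit no non-zero morphism to $P$.
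\end{proof}

\subsection*{The lifting theorem}

To keep track of endolengths we use the localisation $K$ of $k[t]$ at the prime ideal $\fm[t]$. This is a local artinian ring with residue field $K/\fm K=\kappa(t)$. It is flat over $k$ and therefore free. Write $\ell_K$ for the length over $K$, so that $\ell_K(X\otimes_kK)=\ell(X)$.

The following result contains Theorem~\ref{th:intro-lift}.

\begin{thm}\label{th:lift}
Suppose that $\De$ is not of Dynkin type and set $R=\Psi U$. Then $R$ admits no non-zero morphism to a preprojective $H$-module. There are a functor $\Phi\colon\Mod\La\to\Mod H$, preserving direct sums and finite length, and a constant $c$ with the following properties.
\begin{enumerate}
\item For each $H$-module $V$ with $\Hom_H(R,V)=0$ there is a $\La$-module $N$ such that $\Phi(N)\cong V$.
\item If $V$ is in addition an $H\otimes_kK$-module of finite length over $K$, then $N$ can be chosen of endolength at most $c\,\ell_K(V)$.
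\end{enumerate}
\end{thm}
\begin{proof}
The assertion about $R$ follows from Lemmas~\ref{le:closed} and~\ref{le:knit}. Since $\Hom_\La(T,T\oplus U)$ has finite length, we can choose $n$ such that $\Psi'=\Psi_{\G_n}$ agrees with $\Psi$ on $T\oplus U$. Then $\Psi'$ takes values in $\Mod H$. Set
\[W=G_n\oplus U\qquad\text{and}\qquad\Phi=\Psi_{\{W\}}.\]
We have $\Psi'(W)=R$, and for every $\La$-module $N$
\begin{equation}\label{eq:Phi}
\Phi(N)=\Psi'(N)\Big/\sum_{w\colon W\to N}\Im\Psi'(w).
\end{equation}
Thus $\Phi$ is a functor into $\Mod H$, and it preserves direct sums and finite length. Choose a morphism $g\colon T\to W^m$ whose components generate $\Hom_\La(T,W)$ over $k$. It is a monomorphism because $D\La$ is a summand of $W$.

(1) Take a presentation
\[H\otimes_kQ_1\xto{\ \bar f\ }H\otimes_kQ_0\lto V\lto0\]
with free $k$-modules $Q_0,Q_1$. Lifting the entries of the matrix $\bar f$ to $\End_\La(T)$ gives a morphism $f\colon T\otimes_kQ_1\to T\otimes_kQ_0$ with $\Psi'(f)=\bar f$. Define $N$ by the exact sequence
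\[\xi\colon0\lto T\otimes_kQ_1\xto{\ (f,\,g\otimes1)\ }(T\otimes_kQ_0)\oplus(W^m\otimes_kQ_1)\lto N\lto0.\]
Each morphism $T\otimes_kQ_1\to W$ factors through $g\otimes1$, so $\xi_*(W)=0$. By Lemma~\ref{le:closed} and the duality \eqref{eq:vanish} we obtain
\[\xi^*(T\oplus G_n)=0.\]
Now Lemma~\ref{le:exact} provides an exact sequence
\[H\otimes_kQ_1\lto(H\otimes_kQ_0)\oplus(R^m\otimes_kQ_1)\lto\Psi'(N)\lto0,\]
where the first component of the first map is $\bar f$. Hence there is an exact sequence
\[R^m\otimes_kQ_1\xto{\ \iota\ }\Psi'(N)\xto{\ \pi\ }V\lto0.\]
The components of $\iota$ are of the form $\Psi'(w)$ with $w\colon W\to N$. On the other hand, $\pi\Psi'(w)=0$ for every such $w$, since $\Hom_H(R,V)=0$. So the sum in \eqref{eq:Phi} equals the kernel of $\pi$, and $\Phi(N)\cong V$.

(2) Let $d=\ell_K(V)$. We may take $Q_0=K^d$ and $Q_1=K^{d\ell(H)}$, with $\bar f$ a matrix over $H\otimes_kK$. Lift it to a matrix $f$ over $\End_\La(T)\otimes_kK$. Then $\xi$ is a sequence of $\La\otimes_kK$-modules, and the endolength of the $\La$-module $N$ is at most
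\[\ell_K(N)\le d\,\bigl(\ell(T)+m\,\ell(W)\,\ell(H)\bigr).\qedhere\]
\end{proof}

\section{Generic modules for wild strips}\label{se:generic}

A connected hereditary artin algebra is \emph{wild} if its valued graph is neither a Dynkin nor a Euclidean diagram. We show that over a wild algebra many generic modules satisfy the hypothesis of Theorem~\ref{th:lift}, and then we lift them.

\subsection*{Wild hereditary algebras}

We need the following form of wildness.

\begin{thm}[{Ringel \cite{Ri1976}, Crawley-Boevey \cite[\S8]{CB1992}}]\label{th:strict}
Let $H$ be a connected wild hereditary algebra of finite dimension over a field $\kappa$. There are a finite field extension $L/\kappa$ and an $L\langle x,y\rangle$-$H$-bimodule $B$, with $\kappa$ acting centrally and finitely generated projective over $L\langle x,y\rangle$, such that
\[-\otimes_{L\langle x,y\rangle}B\colon\Mod L\langle x,y\rangle\lto\Mod H\]
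is fully faithful.\qed
\end{thm}

The last part of the next proof is an argument of Kerner \cite{Ke1989}. We repeat it because it is needed uniformly for a family of modules over a function field.

\begin{prop}\label{pr:family}
Let $H$ be a connected wild hereditary artin $k$-algebra, and let $R$ be a finitely generated $H$-module with no non-zero morphism to a preprojective module. There are $H\otimes_kK$-modules $V_1,V_2,\dots$ of bounded length over $K$ which, viewed as $H$-modules, are indecomposable, pairwise non-isomorphic, and satisfy $\Hom_H(R,V_j)=0$.
\end{prop}
\begin{proof}
The endomorphism rings of the indecomposable projective $H$-modules are division rings, so $\fm H=0$. Thus $H$ is a $\kappa$-algebra, and $H_K=H\otimes_kK$ equals $H\otimes_\kappa\kappa(t)$. If $F$ is a finite dimensional division algebra over $\kappa$, then $F\otimes_\kappa\kappa(t)$ is again a division ring. It follows that $H_K$ is hereditary and has the same valued quiver as $H$.

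Consider on $\Mod H$ the adjoint functors
\[\t^{-1}=-\otimes_H\Theta\qquad\text{and}\qquad\t=\Hom_H(\Theta,-),\qquad\text{where }\Theta=\Ext^1_H(DH,H).\]
They induce the Auslander-Reiten translations on finite dimensional modules, both over $H$ and over $H_K$. In particular, the indecomposable preprojective and preinjective $H_K$-modules are of the form $X\otimes_kK$, with $X$ preprojective or preinjective over $H$.

Choose $L$ and $B$ as in Theorem~\ref{th:strict}. For $j\ge1$ let $x$ and $y$ act on $L(t)$ as multiplication by $t$ and by $t^j$, and set $M_j=L(t)\otimes_{L\langle x,y\rangle}B$. These are $H_K$-modules whose dimensions over $\kappa(t)$ have a common bound $d$. Every $L[t]$-linear endomorphism of $L(t)$ is a multiplication. Therefore
\[\End_H(M_j)\cong L(t)\qquad\text{and}\qquad\Hom_H(M_i,M_j)=0\quad(i\ne j).\]
Being indecomposable over $H$, the module $M_j$ is not of the form $X\otimes_kK$. So it is a regular $H_K$-module, and the unit $M_j\to\t^n\t^{-n}M_j$ is invertible for all $n\ge0$. By adjunction,
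\[\Hom_H(\t^{-n}M_i,\t^{-n}M_j)\cong\Hom_H(M_i,M_j).\]
For fixed $n$ the modules $V_j=\t^{-n}M_j$ are thus indecomposable and pairwise non-isomorphic over $H$, and they have bounded length over $K$.

It remains to choose $n$. Suppose that $\Hom_H(R,\t^{-n}M_j)\neq0$. Then there is a non-zero $H_K$-linear map $R\otimes_kK\to\t^{-n}M_j$; let $Z$ be an indecomposable summand of its image. As a quotient of $R\otimes_kK$ it is not preprojective, and as a submodule of a regular module it is not preinjective. So $Z$ is regular and $\ell_K(Z)\le\ell(R)$. The functor $\t$ is left exact, hence $\t^nZ$ embeds into $M_j$, and $\ell_K(\t^nZ)\le d$.

The regular $H_K$-modules $Z\ne0$ with $\ell_K(Z)\le\ell(R)$ have only finitely many dimension vectors $z$. The dimension vector of $\t^nZ$ is $\gamma^nz$, where $\gamma$ is the Coxeter transformation. For fixed $z$ the positive vectors $\gamma^nz$ are pairwise different. Indeed, otherwise the sum over a period is a positive vector fixed by $\gamma$. Such a vector lies in the radical of the quadratic form, and it exists only for Euclidean diagrams \cite{HPR1980}. Consequently $\ell_K(\t^nZ)>d$ for all these $Z$ once $n$ is large. For such $n$ we have $\Hom_H(R,V_j)=0$ for all $j$.
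\end{proof}

\subsection*{A criterion for wildness}

Recall from \cite{CB1992} that a module of endolength at most $d$ is a direct sum of indecomposable modules of endolength at most $d$.

\begin{thm}\label{th:strip}
Over a generically tame artin algebra, the base of every strip is of Dynkin or Euclidean type.
\end{thm}
\begin{proof}
Suppose that the base of some strip is neither Dynkin nor Euclidean. Take $H$, $R$, $\Phi$ from Theorem~\ref{th:lift} and the modules $V_j$ from Proposition~\ref{pr:family}. There are $\La$-modules $N_j$ of bounded endolength with $\Phi(N_j)\cong V_j$. Since $\Phi$ preserves direct sums and $V_j$ is indecomposable, we may replace $N_j$ by an indecomposable summand. The length of $V_j$ over $k$ is infinite, and so is that of $N_j$. Thus the $N_j$ are generic. They are pairwise non-isomorphic because the $V_j$ are. Infinitely many of them have the same endolength, so $\La$ is not generically tame.
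\end{proof}

\section{Almost split sequences for tame algebras}\label{se:tame}

In this section we apply Theorem~\ref{th:strip}. The three lemmas hold for an arbitrary artin algebra.

\subsection*{Right stable orbits}

A $\t$-orbit in $\Ga_\La$ is \emph{right stable} if it contains no injective module. Let $\cO$ be a union of right stable orbits, viewed as a full subquiver of $\Ga_\La$. Its \emph{orbit graph} has the orbits as vertices, two of them being adjacent when there is an arrow between them. We call $\cO$ \emph{connected} if this graph is connected. Note that $\t^{-1}$ takes paths in $\cO$ to paths in $\cO$.

The first two lemmas are variants of results of Liu on semi-stable components \cite{Li1993b}. We give direct proofs of what is needed.

\begin{lem}\label{le:cycle}
Suppose that $\cO$ is connected and contains an oriented cycle. Then $\ell(\t^{-n}X)$ grows at most linearly in $n$, for every $X\in\cO$.
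\end{lem}
\begin{proof}
By \eqref{eq:length} and connectedness it suffices to prove this for one module in $\cO$. So we may assume that no module in $\cO$ is $\t$-periodic. Choose a path
\[X_0\lto X_1\lto\cdots\lto X_p\]
in $\cO$ of minimal length $p\ge1$ such that $X_0=\t^{-s}X_p$ for some $s\ge0$. Extend it to the left by $X_{i-p}=\t^{-s}X_i$.

We claim that $X_{i+1}\ne\t^{-1}X_{i-1}$ for all $i<p$. Suppose that equality holds. If $p=1$, then $X_{i-1}=\t^{-2s-1}X_{i-1}$, which is impossible. If $p\ge2$, then the path from $X_{i+1-p}=\t^{-s-1}X_{i-1}$ to $X_{i-1}$ has length $p-2$. This contradicts non-periodicity for $p=2$ and minimality for $p>2$. So the infinite path is sectional. There are no sectional cycles \cite{BS1983}, and therefore $s\ge1$.

For $i<p$ and $n\ge0$ set $d_i(n)=\ell(\t^{-n}X_i)-\ell(\t^{-n}X_{i+1})$. The vertex $\t^{-n}X_i$ has the two different immediate successors $\t^{-n}X_{i+1}$ and $\t^{-n-1}X_{i-1}$. Thus \eqref{eq:length} gives $d_{i-1}(n+1)\le d_i(n)$, and so
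\[d_i(n+p+s)=d_{i-p}(n+p)\le d_i(n).\]
Each $d_i$ is therefore bounded above. The same is then true of
\[d_0(n)+\dots+d_{p-1}(n)=\ell(\t^{-n-s}X_p)-\ell(\t^{-n}X_p).\qedhere\]
\end{proof}

\begin{lem}\label{le:base}
Suppose that $\cO$ is connected, consists of finitely many orbits, and contains an arrow but no oriented cycle. Then $\cO$ contains a strip whose base meets each orbit exactly once.
\end{lem}
\begin{proof}
Write $X\le Y$ if there is a path from $X$ to $Y$ in $\cO$. This is a partial order. An arrow $X\to Y$ yields an arrow $Y\to\t^{-1}X$, so we can choose representatives $X_1,\dots,X_q$ of the orbits such that each is the start of an arrow in $\cO$. Then
\[X_i<\t^{-1}X_i<\t^{-2}X_i<\cdots.\]
If the orbits of $X_i$ and $X_j$ are adjacent, there is an arrow $\t^{-m}X_i\to\t^{-n}X_j$ with $m,n\ge0$. By connectedness there is hence some $e\ge0$ with $X_i\le\t^{-e}X_j$ for all $i,j$. Set
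\[M=\t^{-e-1}X_1\qquad\text{and}\qquad\cS=\{Y\in\cO\mid M\le Y\}.\]
If $Y\in\cS$ and $\t^{-n}Y=X_i$ with $n\ge0$, then $M\le\t^{-n}M\le X_i\le\t^{-e}X_1<M$, which is absurd. So every module in $\cS$ has the form $\t^{-n}X_i$ with $n\ge1$. In particular, it is not projective, and $\cS$ is closed under $\t^{-1}$. Also, $\cS$ meets each orbit since $M\le\t^{-2e-1}X_i$.

Let $\De$ consist of the first module of $\cS$ in each orbit. Then $\cS=\bigcup_{n\ge0}\t^{-n}\De$, and condition (1) of Definition~\ref{de:strip} holds. If $X\to Y$ is an arrow in $\cS$ and $X\notin\De$, then $\t X\in\cS$ and the arrow $\t X\to\t Y$ shows that $\t Y\in\cS$. So $Y\notin\De$, and this is condition (2). Each arrow of $\cO$ is moved into $\cS=\bbN\De$ by a power of $\t^{-1}$. Therefore the underlying graph of $\De$ is the orbit graph of $\cO$, and $\De$ is connected.
\end{proof}

The proof also shows that the orbit graph of any $\cO$ without oriented cycles is a valued graph: an edge inherits the valuation of the arrows between the two orbits.

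\subsection*{Five terms in the middle}

The following estimate is in the spirit of the proofs of the Bautista--Brenner theorem in \cite{Kr1994,Li1993a}.

\begin{lem}\label{le:growth}
Let $0\to X\to E\to Z\to0$ be almost split, and let $Y_1,\dots,Y_q$ be pairwise non-isomorphic indecomposable non-injective summands of $E$. Denote by $(a_i,b_i)$ the valuation of $X\to Y_i$, and suppose that
\begin{equation}\label{eq:hyp}
\sum_ia_ib_i\ge5\qquad\text{and}\qquad\sum_ia_i\min\{\ell(Y_i),\,b_i\ell(Z)\}\le2\ell(Z).
\end{equation}
Then $X$ and all $Y_i$ have right stable orbits, and $\ell(\t^{-n}Z)\ge2^n\ell(Z)$ for $n\ge0$.
\end{lem}
\begin{proof}
Put $z=\ell(Z)$, $z'=\ell(\t^{-1}Z)$, $y_i'=\ell(\t^{-1}Y_i)$, and $m_i=\min\{\ell(Y_i),b_iz\}$. The arrow $Y_i\to Z$ has valuation $(b_i,a_i)$. So \eqref{eq:length} gives $y_i'\ge b_iz-\ell(Y_i)$, and therefore $y_i'\ge b_iz-m_i$. The arrow $Z\to\t^{-1}Y_i$ has valuation $(a_i,b_i)$, hence
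\begin{equation}\label{eq:step}
z+z'\ge\sum_ia_iy_i'\ge5z-2z=3z.
\end{equation}
It follows that $z'\ge2z$. In particular, $Z$ is not injective, and $\sum_ia_iy_i'\le2z'$.

Suppose that $\t^{-1}Y_j$ is injective. Then $y_j'>b_jz'$ by \eqref{eq:length}, and \eqref{eq:step} yields
\[z+z'>a_jb_jz'+\sum_{i\ne j}a_iy_i'.\]
As $z<z'$, this forces $a_jb_j=1$. But then
\[z>\sum_{i\ne j}a_iy_i'\ge\sum_{i\ne j}a_i(b_iz-m_i)\ge4z-2z,\]
a contradiction. We have shown that the almost split sequence starting in $Z$ and the modules $\t^{-1}Y_i$ satisfy the hypotheses of the lemma again. Now use induction.
\end{proof}

\begin{thm}\label{th:weight}
Let $\La$ be a generically tame artin algebra and $0\to X\to E\to Z\to0$ an almost split sequence. Let $Y_1,\dots,Y_q$ represent the indecomposable summands of $E$ that are not both projective and injective, and let $(a_i,b_i)$ be the valuation of $X\to Y_i$. Then
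\[\sum_{i=1}^qa_ib_i\le4.\]
\end{thm}
\begin{proof}
Suppose that the sum is at least $5$. The duality $D$ interchanges the roles of $X$ and $Z$ and preserves the pairs $(a_i,b_i)$. Generic tameness also passes to the opposite algebra, because there is a bijection between generic left and right modules which preserves endolength \cite[\S6]{CB1992}. So we may assume that $\ell(X)\le\ell(Z)$, and then
\[\sum_ia_i\ell(Y_i)\le\ell(X)+\ell(Z)\le2\ell(Z).\]
If no $Y_i$ is injective, then the hypotheses of Lemma~\ref{le:growth} hold.

Otherwise let $Y_1$ be injective, so that it is not projective. Then $\ell(Y_1)>b_1\ell(Z)$. The above inequality implies $a_1=b_1=1$ and
\[\sum_{i>1}a_i\ell(Y_i)<\ell(X).\]
A projective summand of $E$ is longer than $X$, so none of the $Y_i$ is projective. Furthermore,
\[\sum_ia_i\min\{\ell(Y_i),\,b_i\ell(X)\}\le\ell(X)+\sum_{i>1}a_i\ell(Y_i)\le2\ell(X).\]
In this case the hypotheses of Lemma~\ref{le:growth} hold for the dual sequence.

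Passing to the opposite algebra if necessary, we may thus assume that the lemma applies to the given sequence. The orbits of $X,Y_1,\dots,Y_q$ are then right stable, and their union $\cO$ is connected. The lengths $\ell(\t^{-n}X)$ grow exponentially, so $\cO$ has no oriented cycle by Lemma~\ref{le:cycle}. Lemma~\ref{le:base} provides a strip $\bbN\De$ in $\cO$ which contains the arrows $\t^{-n}X\to\t^{-n}Y_i$ for large $n$.

The arrows of $\bbN\De$ starting in $\t^{-n}X$ correspond bijectively to the edges of $\De$ at one vertex. The sum of the products $ab$ over these edges is therefore at least $5$. In a Dynkin or Euclidean diagram this sum is at most $4$ at every vertex. This contradicts Theorem~\ref{th:strip}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:five}]
An indecomposable summand of the middle term which is projective and injective is longer than both $X$ and $Z$. So at most one of $Y_1,\dots,Y_r$ is of this kind. By Theorem~\ref{th:weight}, the number of the remaining summands is at most four.
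\end{proof}

\begin{rem}
The bound is attained. Consider the incidence algebra over a field of the poset consisting of a least element, a greatest element, and four incomparable elements between them. It has an indecomposable projective-injective module $P$, and the middle term of the almost split sequence starting in $\rad P$ is the direct sum of $P$ and four simple modules. The algebra is tame. Indeed, all other indecomposable modules are annihilated by the square of the radical, and the non-trivial components of the separated quiver are of type $\widetilde D_4$.
\end{rem}

\subsection*{The shape of components}

By an \emph{infinite Dynkin diagram} we mean one of $A_\infty$, $B_\infty$, $C_\infty$, $D_\infty$, $A_\infty^\infty$. These are the infinite connected valued graphs all of whose finite connected full subgraphs are Dynkin diagrams; see \cite{HPR1980}.

\begin{thm}\label{th:shape}
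Let $\La$ be a generically tame artin algebra, and let $\cO$ be a connected union of right stable orbits without oriented cycles. Then the orbit graph of $\cO$ is a Dynkin diagram, a Euclidean diagram, or an infinite Dynkin diagram.
\end{thm}
\begin{proof}
By Lemma~\ref{le:base}, each finite connected full subgraph having an edge is the underlying graph of the base of a strip. So it is Dynkin or Euclidean by Theorem~\ref{th:strip}. This settles the case of a finite orbit graph. If the graph is infinite, then each finite connected full subgraph is properly contained in another one, and it is therefore Dynkin.
\end{proof}

There is a dual statement for orbits that contain no projective module.

\begin{proof}[Proof of Theorem~\ref{th:regular}]
By results of Happel, Preiser and Ringel \cite{HPR1980} and of Zhang \cite{Zh1991}, a regular component is a stable tube or of the form $\bbZ\De$, with $\De$ a connected valued quiver without oriented cycles. In the second case Theorem~\ref{th:shape} applies, and it remains to exclude that $\De$ is Dynkin or Euclidean. This is well known. The length is a positive additive function on $\bbZ\De$. No such function exists in the Dynkin case, and in the Euclidean case it is bounded. But a component whose modules have bounded length is finite \cite[Chapter~VI]{ARS1995}.
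\end{proof}

\subsection*{Some questions}

(1) Can a tame algebra have a component of the form $\bbZ A_\infty$? All strips in such a component are of Dynkin type, so Theorem~\ref{th:lift} gives no information.

(2) Does $\ell(\t^{-n}X)$ grow at most linearly in $n$ for every finitely generated module $X$ over a generically tame algebra?

(3) The exactness in the proof of Theorem~\ref{th:lift} comes from the defect formula, which is available in every locally finitely presented Grothendieck category \cite{Kr2016}. For which of these categories is there an analogue of Theorem~\ref{th:five}?

\end{document}
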